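\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}{Example}
\numberwithin{equation}{section}

\def\fa{{\mathcal F}}
\def\L{{\mathcal L}}
\def\O{{\mathcal O}}
\def\bc{{\mathbb C}}
\def\re{{\mathbb R}}
\def\bz{{\mathbb Z}}
\def\bp{{\mathbb P}}
\def\la{{\lambda}}
\def\be{{\beta}}
\def\al{{\alpha}}
\def\vr{{\varphi}}
\def\Om{{\Omega}}
\def\Ga{{\Gamma}}
\def\wh{\widehat}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Unstable compact holomorphic foliations\\ of codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a compact complex manifold with a nonsingular holomorphic
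foliation of codimension two whose leaves are all compact and have unbounded
volume. Off a smooth hypersurface the foliation is a fibration. Each leaf in
that hypersurface has infinite holonomy, generated by
$(x,y)\mapsto(x+iy,y)$. Thus the stability theorem of Epstein,
Edwards--Millett--Sullivan and Vogt for codimension two has no holomorphic
analogue, and the holomorphic periodic orbit conjecture is true in codimension
one and in no other codimension. The example is explicit. It is obtained from
an affine action on $\bc^9$ and an arithmetic group over a cubic field.
\end{abstract}

\section*{Introduction}

The stability theorems of Reeb \cite{Reeb} say that a compact leaf with finite
holonomy has arbitrarily small invariant neighborhoods and that, in codimension
one, such local information often determines the whole foliation. In
particular, a codimension one foliation of a closed manifold by compact leaves
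is stable, i.e., every leaf has a basis of invariant neighborhoods. Sc\'ardua
and Seade \cite{SS} showed that this remains true in the presence of Bott-Morse
singularities.

The \emph{periodic orbit conjecture}, which goes back to Reeb and Haefliger,
asserts the same in every codimension: a foliation of a compact manifold with
all leaves compact is stable. For smooth foliations the answer is known in each
codimension. It is affirmative in codimension two, by Epstein \cite{Ep1},
Edwards, Millett and Sullivan \cite{EMS} and Vogt \cite{Vo}. It is negative in
codimension four, by Sullivan and Thurston \cite{Su}, and in codimension three,
by Epstein and Vogt \cite{EV}.

The question for holomorphic foliations of compact complex manifolds has been
studied since the 1970s, notably by Holmann \cite{Ho2}. Stability holds in
complex codimension one (Kaup \cite{Ka}), for the orbits of a holomorphic vector
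field (Holmann \cite{Ho1}), and on K\"ahler manifolds (\cite{EMS}; see also
Pereira \cite{Pe}). An example of M\"uller shows that it can fail when the
ambient manifold is not compact (see \cite{Ho2}). Recently Rib\'on
\cite{Ri1,Ri2}, who records the general problem as open, took up the first
undecided case, that of codimension two. He proved that such a foliation is
stable on some compact invariant analytic set $V$ of codimension at most one.
The conjecture in codimension two says that $V$ can be taken to be the whole
manifold.

In this article we show that it cannot. We prove:

\medskip
\noindent{\bf Theorem A}. {\sl There is a compact connected complex manifold
$X$, of dimension $19$, with a nonsingular holomorphic foliation $\fa$ of
codimension two, all of whose leaves are compact, and which is not stable. More
precisely, there is a smooth connected invariant hypersurface $D\subset X$ such
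that:
\begin{itemize}
\item[\rm(i)] The leaves in $X\setminus D$ are the fibers of a proper
holomorphic submersion onto a complex surface.
\item[\rm(ii)] The leaves in $D$ are the fibers of a holomorphic submersion of
$D$ onto an elliptic curve. The holonomy group of each of them is infinite
cyclic, generated by the germ $(x,y)\mapsto(x+iy,y)$.
\item[\rm(iii)] No leaf in $D$ is stable, the volume of the leaves is
unbounded, and the leaf space is not Hausdorff.
\end{itemize}}
\medskip

In view of Kaup's theorem the codimension is the least possible. So the problem
is settled in every codimension, and the answer is different from the real one:

\medskip
\noindent{\bf Corollary}. {\sl Let $\ell\ge1$. All compact holomorphic
foliations of codimension $\ell$ on compact complex manifolds are stable if and
only if $\ell=1$.}
\medskip

The main step towards Theorem A is to realize a certain projective action as
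the transverse structure of a holomorphic foliation by compact leaves. Let $T$
be the complex projective plane with one point removed. The integral Heisenberg
group $N_\bz$ acts on $T$ by projective maps and preserves a function
$\rho\colon T\to(-\infty,+\infty]$ which is infinite exactly on the line at
infinity (Example~\ref{ex:model}).

\medskip
\noindent{\bf Theorem B}. {\sl There are a connected complex manifold
$\wh\Om$ of dimension $19$, a group $\Ga$ of biholomorphisms acting freely and
properly discontinuously on it, an epimorphism $\Ga\to N_\bz$, and an
equivariant surjective holomorphic submersion $\Phi\colon\wh\Om\to T$, such that:
\begin{itemize}
\item[\rm(i)] Each fiber of $\Phi$ is connected, and its stabilizer in $\Ga$
acts on it with compact quotient.
\item[\rm(ii)] For each $c\in\re$ the set $\{\rho\circ\Phi\ge c\}$ has compact
image in $\Ga\backslash\wh\Om$.
\end{itemize}}
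\medskip

The manifold $X$ is obtained by closing up the end $\rho\to-\infty$ of
$\Ga\backslash\wh\Om$ with a hypersurface. The function $\rho$ then gives a
foliation of the kind studied in \cite{SS}, and with it a topological
description of $X$:

\medskip
\noindent{\bf Theorem C}. {\sl There is a Bott-Morse function
$f\colon X\to[0,1]$, constant on the leaves of $\fa$, whose critical set
consists of two connected complex hypersurfaces $Y=f^{-1}(0)$ and
$D=f^{-1}(1)$. Hence $X$ is the union of two $2$-disc bundles, over $Y$ and over
$D$, and $D$ is a stable set of $\fa$ although none of its leaves is stable.}
\medskip

We use three classical ideas. The transverse dynamics imitates Thurston's flow
on a Heisenberg nilmanifold \cite{Su}. Real translations and real dilations are
made cocompact by means of a number field, as for Inoue surfaces \cite{In} and
their generalizations \cite{OT,MO}. The end is closed up like a cusp of a ball
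quotient. The new ingredient is the affine action of
Section~\ref{sec:local}. It turns a non-holomorphic action on real variables
into a holomorphic one, and it is proper on a suitable open set. The proofs of
Theorems A, B and C are self-contained.

Unless we say otherwise, dimensions and codimensions of complex manifolds and of
holomorphic foliations are complex, and foliations are nonsingular.

\section{Definitions and examples}

\begin{Definition}
A foliation $\fa$ of a manifold $M$ is \emph{compact} if all its leaves are
compact. A compact invariant set $B\subset M$ is \emph{stable} if each
neighborhood of $B$ contains an invariant neighborhood of $B$. A compact
foliation is \emph{stable} if all its leaves are stable.
\end{Definition}

For a compact foliation of a compact manifold, stability is equivalent to each
of the following conditions: all holonomy groups are finite; the leaf space is
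Hausdorff; the volume of the leaves is bounded \cite{Ep2}. In our example we
shall check directly that all of them fail.

We often use the following standard fact. Let $P\to B$ be a principal bundle of
manifolds with structure group a Lie group $H$ acting on the left, and let
$\Lambda\subset H$ be a \emph{uniform lattice}, that is, a discrete subgroup with
compact quotient. Then $\Lambda$ acts freely and properly discontinuously on
$P$, and $\Lambda\backslash P\to B$ is a fiber bundle with compact fiber
$\Lambda\backslash H$; in particular it is a proper map. Principal bundles are
understood in the topological sense.

\subsection{Examples}

\begin{Example}[Inoue surfaces]\label{ex:inoue}
Let $\al>1$ be the real root of $t^3-t-1$, and let $\al'$ be one of the two
non-real roots. The ring $\O=\bz[\al]$ has the embedding $e\mapsto e'$ into
$\bc$ which sends $\al$ to $\al'$, and $e\mapsto(e,e')$ identifies $\O$ with a
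uniform lattice in $\re\times\bc$. Since $\al(\al^2-1)=1$, the number $\al$ is a
unit of $\O$. The translations by $\O$ and the map
$(z,v)\mapsto(\al z,\al'v)$ generate a group which acts on
$\{\Im z>0\}\times\bc$ with compact quotient. This quotient is an Inoue surface
\cite{In}. We keep the notation $\al,\al',\O$ throughout.
\end{Example}

\begin{Example}[The transverse model]\label{ex:model}
Let $N=\bc\times\re$ be the Heisenberg group, with product
\begin{equation}\label{eq:heis}
(\la,\tau)(\la',\tau')=\bigl(\la+\la',\ \tau+\tau'+2\Im(\la\overline{\la'})\bigr).
\end{equation}
Its center is $Z=\{0\}\times\re$, and $N_\bz=\bz[i]\times\bz$ is a uniform
lattice. The group $N$ acts on $T=\bp^2\setminus\{[0:0:1]\}$ by
\begin{equation}\label{eq:proj}
[s_0:s_1:s_2]\mapsto
\bigl[s_0:s_1+\la s_0:s_2-2\bar\la s_1+(i\tau-|\la|^2)s_0\bigr].
\end{equation}
The surface $T$ is covered by the two charts $[1:w:\zeta]$ and $[y:1:x]$. In the
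first one the action is
\begin{equation}\label{eq:aff}
(w,\zeta)\mapsto\bigl(w+\la,\ \zeta-2\bar\la w-|\la|^2+i\tau\bigr).
\end{equation}
Put $T_\infty=\{y=0\}$, and
\[
\rho=\Re\zeta+|w|^2\ \text{ on } T\setminus T_\infty,\qquad
\rho=+\infty\ \text{ on } T_\infty .
\]
The following facts are immediate from these formulas.
\begin{itemize}
\item[(a)] The orbits of $N$ are the level sets of $\rho$.
\item[(b)] The action is free on $T\setminus T_\infty$. On $T_\infty$ it is
given by $x\mapsto x-2\bar\la$, so every point of $T_\infty$ has stabilizer $Z$.
\item[(c)] The element $(0,\tau)\in Z$ acts by $(x,y)\mapsto(x+i\tau y,y)$.
\end{itemize}
The germ $(x,y)\mapsto (x+iy,y)$ is the standard example of a germ of infinite
order with finite orbits (cf.\ \cite{Ri1}).
\end{Example}

\begin{Example}[Thurston's circles]
This example is only for motivation. Consider the map
$N\times\bc\to T$, $(n,y)\mapsto n\cdot[y:1:0]$. Its fiber over a point with
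$0<\rho<\infty$ is a circle, which projects onto a round circle of radius
$\sqrt\rho$ in $N/Z=\bc$. Its fiber over a point of $T_\infty$ is an orbit of
$Z$, which closes up modulo $N_\bz$. So longer and longer circles converge to the
fibers of the nilmanifold $N_\bz\backslash N$. This is the mechanism of
Thurston's example \cite{Su}. Theorem B replaces these circles with compact
complex manifolds which depend holomorphically on the point of $T$.
\end{Example}

\section{Holonomy and local instability}\label{sec:local}

In this section we prove Theorem B and compute the holonomy of the resulting
foliation.

\subsection{An affine action on $\bc^9$}

We write the points of $\bc^9$ as $(a,b,p,q;z_1,\dots,z_5)$ and consider four
families of complex affine transformations. Coordinates which are not listed
are left unchanged.

\smallskip
(1) For $t,\sigma\in\re$ and $c_1,c_2,d\in\bc$, the map $k(t,\sigma,c_1,c_2,d)$
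is
\begin{gather*}
z_1\mapsto z_1+ta+c_1,\qquad z_2\mapsto z_2+tb+c_2,\qquad
z_3\mapsto z_3-\bar c_1a+i\sigma,\\
z_4\mapsto z_4+2tp+\bar c_2a+d,\qquad z_5\mapsto z_5+\bar c_1b-\bar d .
\end{gather*}

(2) For $\be\in\bc$, the map $u(\be)$ is
\begin{gather*}
b\mapsto b+\be a,\qquad q\mapsto q+2\be p,\\
z_2\mapsto z_2+\be z_1,\qquad z_4\mapsto z_4-\bar\be z_3,\qquad
z_5\mapsto z_5-\be z_3 .
\end{gather*}

(3) For $(\la,\tau)\in N$, the map $n(\la,\tau)$ is
\[
b\mapsto b+\bar\la,\quad p\mapsto p+\la a,\quad
q\mapsto q+2\la b+|\la|^2+i\tau,\quad z_4\mapsto z_4+\la z_1 .
\]

(4) For $(\mu,\kappa)\in A:=\re_{>0}\times\re_{>0}$, the map
$\delta(\mu,\kappa)$ sends $(a,b,p,q;z_1,\dots,z_5)$ to
\[
(\mu a,\ b,\ \mu p,\ q;\ \kappa z_1,\ \kappa\mu^{-1}z_2,\ \kappa\mu z_3,\
\kappa z_4,\ \kappa z_5).
\]

\begin{Lemma}\label{lem:group}
These formulas define faithful actions of the vector groups
$K=\re^2\times\bc^3$ and $\bc$, of $N$, and of $A$. The maps $n$ commute with the
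maps $u$ and $\delta$. For $k=k(t,\sigma,c_1,c_2,d)$, $u=u(\be)$,
$n=n(\la,\tau)$ and $\delta=\delta(\mu,\kappa)$ one has
\begin{align}
uku^{-1}&=k(t,\ \sigma,\ c_1,\ c_2+\be c_1,\ d-i\sigma\bar\be),\label{eq:uk}\\
nkn^{-1}&=k(t,\ \sigma,\ c_1,\ c_2-t\bar\la,\ d+\la c_1),\label{eq:nk}\\
\delta k\delta^{-1}&=k(\kappa\mu^{-1}t,\ \kappa\mu\sigma,\ \kappa c_1,\
\kappa\mu^{-1}c_2,\ \kappa d),\qquad
\delta u\delta^{-1}=u(\mu^{-1}\be).\label{eq:dk}
\end{align}
\end{Lemma}

\begin{proof}
The maps $k$ and $u$ are additive in their parameters, because they add to
each coordinate a function of coordinates which they fix. Applying first
$n(\la',\tau')$ and then $n(\la,\tau)$ adds to $q$ the quantity
\[
2(\la+\la')b+|\la|^2+|\la'|^2+2\la\overline{\la'}+i(\tau+\tau'),
\]
in agreement with \eqref{eq:heis}. In either order, $u(\be)$ and $n(\la,\tau)$
add to $q$ the quantity $2\be p+2\la b+2\la\be a+|\la|^2+i\tau$, and on the other
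coordinates they clearly commute. The relations involving $\delta$ follow by
comparing the weights of the terms in (1), (2) and (3).

Write $\omega=(a,b,p,q)$ and $k(\omega,z)=(\omega,z+F(\omega))$. If
$g(\omega,z)=(g\omega,L_gz)$ with $L_g$ linear, then $gkg^{-1}$ adds
$L_gF(g^{-1}\omega)$ to $z$. For $g=u$ or $g=n$ the first and third components of
this vector are those of $F(\omega)$. For $g=u$ the second, fourth and fifth are
\begin{align*}
t(b-\be a)+c_2+\be(ta+c_1)&=tb+(c_2+\be c_1),\\
2tp+\bar c_2a+d-\bar\be(-\bar c_1a+i\sigma)
&=2tp+\overline{(c_2+\be c_1)}\,a+(d-i\sigma\bar\be),\\
\bar c_1(b-\be a)-\bar d-\be(-\bar c_1a+i\sigma)
&=\bar c_1b-\overline{(d-i\sigma\bar\be)} .
\end{align*}
For $g=n$ they are
\begin{align*}
t(b-\bar\la)+c_2&=tb+(c_2-t\bar\la),\\
2t(p-\la a)+\bar c_2a+d+\la(ta+c_1)
&=2tp+\overline{(c_2-t\bar\la)}\,a+(d+\la c_1),\\
\bar c_1(b-\bar\la)-\bar d&=\bar c_1b-\overline{(d+\la c_1)} .
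\end{align*}
This proves \eqref{eq:uk} and \eqref{eq:nk}.
\end{proof}

Thus the maps $k\,u(\be)$ form a nilpotent Lie group $U=K\rtimes\bc$ of real
dimension $10$, and the group $U\rtimes(N\times A)$ acts holomorphically on
$\bc^9$.

\subsection{The orbit space}

Consider the real polynomial functions
\begin{gather*}
m=p-a\bar b,\qquad h=\Re q-|b|^2,\\
r=2\Re(z_3+\bar az_1),\qquad \vr=z_4+\bar z_5-\bar bz_1-a\bar z_2 .
\end{gather*}
Here $h$ and $r$ are real valued, while $m$ and $\vr$ are complex valued. Put
\[
\Delta=|m|^2+h|a|^2\in\re,\qquad \psi=|a|^2\vr-rm\in\bc .
\]

\begin{Lemma}\label{lem:inv}
The functions $(a,m,h,r,\vr)$ are invariant under $N$. Under $k$, $u(\be)$ and
$\delta(\mu,\kappa)$ they are transformed, respectively, into
\begin{gather}
(a,\ m,\ h,\ r+2t|a|^2,\ \vr+2tm),\label{eq:kact}\\
(a,\ m-\bar\be|a|^2,\ h+2\Re(\be m)-|\be|^2|a|^2,\ r,\ \vr-\bar\be r),
\label{eq:uact}\\
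(\mu a,\ \mu m,\ h,\ \kappa\mu r,\ \kappa\vr).\notag
\end{gather}
The functions $(a,\psi,\Delta)$ are invariant under $U\rtimes N$, and
$\delta(\mu,\kappa)$ transforms them into $(\mu a,\kappa\mu^2\psi,\mu^2\Delta)$.
\end{Lemma}

\begin{proof}
The increments of $m$, $h$ and $\vr$ under $n(\la,\tau)$ are
\[
\la a-a\la,\qquad 2\Re(\la b)+|\la|^2-\bigl(2\Re(\la b)+|\la|^2\bigr),\qquad
\la z_1-\la z_1,
\]
and these vanish. Under $k$ the increment of $r$ is
\[
2\Re\bigl(-\bar c_1a+i\sigma+\bar a(ta+c_1)\bigr)=2t|a|^2,
\]
and that of $\vr$ is
\[
(2tp+\bar c_2a+d)+(c_1\bar b-d)-\bar b(ta+c_1)-a(t\bar b+\bar c_2)=2tm .
\]
Under $u(\be)$ the increment of $h$ is
$2\Re(\be p)-2\Re(\be a\bar b)-|\be|^2|a|^2$, and that of $\vr$ is
\[
-\bar\be z_3-\bar\be\bar z_3-\bar\be\bar az_1-\bar\be a\bar z_1=-\bar\be r .
\]
The remaining entries are clear. The invariance of $\Delta$ and $\psi$ follows
by substituting \eqref{eq:kact} and \eqref{eq:uact}.
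\end{proof}

Define open sets
\begin{align*}
\Om&=\{\psi\ne0\}\cap\bigl(\{a\ne0\}\cup\{r>0\}\bigr)\subset\bc^9,\\
Q&=\{(a,\psi,\Delta)\in\bc\times\bc^*\times\re:\ a\ne0\ \text{ or }\ \Delta>0\}.
\end{align*}
By Lemma~\ref{lem:inv}, $\Om$ is invariant under $U\rtimes(N\times A)$. At a
point of $\Om$ with $a=0$ we have $m=p$ and $\psi=-rp\ne0$, hence
$\Delta=|p|^2>0$. Therefore $(a,p)\ne(0,0)$ everywhere on $\Om$, and we have a map
\[
\pi=(a,\psi,\Delta)\colon\Om\to Q .
\]

\begin{Proposition}\label{prop:bundle}
The map $\pi\colon\Om\to Q$ is a principal bundle with group $U\rtimes N$.
\end{Proposition}

\begin{proof}
Let $K_0\subset K$ be given by $t=0$, and put $H=K_0\rtimes N$. By
Lemma~\ref{lem:group}, $H$ is normal in $U\rtimes N$, and the quotient is
$\re\times\bc$, with coordinates $(t,\be)$.

Given a point of $\bc^9$, a unique element of $N$ moves it to a point with
$b=0$ and $\Im q=0$. The group $K_0$ does not change $(a,b,p,q)$, and a unique
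element of $K_0$ then gives $z_1=z_2=z_5=0$ and $\Im z_3=0$: we solve for $c_1$
and $c_2$, and then for $d$ and $\sigma$. By Lemma~\ref{lem:inv} the point
obtained is
\[
(a,\,0,\,m,\,h;\ 0,\,0,\,r/2,\,\vr,\,0).
\]
So $H$ acts freely, and its orbits are the fibers of $(a,m,h,r,\vr)$.

We now show that $\re\times\bc$, acting by \eqref{eq:kact} and \eqref{eq:uact},
is simply transitive on the set of $H$-orbits in $\Om$ over a given point
$(a,\psi,\Delta)\in Q$.

Suppose that $a\ne0$. There is a unique $(t,\be)$ which gives $m=0$ and $r=0$.
After this, $h=\Delta/|a|^2$ and $\vr=\psi/|a|^2$ are determined.

Suppose that $a=0$. Then $m$ and $r$ are fixed by the action. The conditions
$|m|^2=\Delta$, $rm=-\psi$ and $r>0$ determine them: $r=|\psi|/\sqrt\Delta$ and
$m=-\psi/r\ne 0$. On the remaining variables $(h,\vr)\in\re\times\bc$, the element
$(t,\be)$ acts as the translation by
\[
\bigl(2\Re(\be m),\ 2tm-\bar\be r\bigr).
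\]
If this vector is zero, then $\be m=2t|m|^2/r$ is real and has zero real part,
so $t=0$ and $\be=0$. An injective linear map $\re^3\to\re^3$ is bijective, so the
action is simply transitive in this case too.

Thus the nonempty fibers of $\pi$ are free orbits of $U\rtimes N$. The formulas
\begin{align}
e_1(a,\psi,\Delta)&=\bigl(a,\,0,\,0,\,\Delta/|a|^2;\ 0,\,0,\,0,\,\psi/|a|^2,\,0\bigr),
\label{eq:sec}\\
e_2(a,\psi,\Delta)&=\bigl(a,\,0,\,-\sqrt\Delta\,\psi/|\psi|,\,0;\
0,\,0,\,|\psi|/(2\sqrt\Delta),\,0,\,0\bigr)\notag
\end{align}
define continuous sections of $\pi$ over the open sets $V_1=\{a\ne0\}$ and
$V_2=\{\Delta>0\}$, which cover $Q$. For $j=1,2$ the map
\[
(U\rtimes N)\times V_j\to\pi^{-1}(V_j),\qquad (g,v)\mapsto g\,e_j(v),
\]
is a continuous bijection between manifolds of the same real dimension
$13+5=18$. By invariance of domain it is a homeomorphism.
\end{proof}

\begin{Remark}
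The formulas have the following origin. The functions $|a|^2,m,-h$ are the
entries of a Hermitian $2\times2$ matrix of determinant $-\Delta$, on which
$u(\be)$ acts by a triangular change of basis. The pair $(r,\vr)$ is the first
row of a second Hermitian matrix, and $t$ adds to it a real multiple of the first
matrix. This action is not holomorphic. The variables $z_j$ and the group $K_0$
serve to lift it to a holomorphic one. The inequality $r>0$ in the definition of
$\Om$ is essential: without it $\pi$ would have two orbits over each point with
$a=0$, and the orbit space would not be Hausdorff.
\end{Remark}

The group $A$ acts on $Q$ by $(a,\psi,\Delta)\mapsto(\mu a,\kappa\mu^2\psi,\mu^2\Delta)$.
This gives a homeomorphism
\begin{equation}\label{eq:Q}
Q\cong A\times Q_0,\qquad Q_0=\{(a,\psi,\Delta)\in Q:\ |a|^4+\Delta^2=1,\ |\psi|=1\}.
\end{equation}
The function $\rho_Q=\Delta/|a|^2\colon Q\to(-\infty,+\infty]$ is continuous and
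$A$-invariant. For each $c\in\re$ the set
\begin{equation}\label{eq:cpt}
Q_0\cap\{\rho_Q\ge c\}=\{|a|^4+\Delta^2=1,\ |\psi|=1,\ \Delta\ge c|a|^2\}
\end{equation}
is compact. The space $Q$ is connected. So is every level set of $\rho_Q$, since
it is homeomorphic to $\bc^*\times\bc^*$ for a finite level, and to
$\bc^*\times\re_{>0}$ for the level $+\infty$.

\subsection{The lattice}

Use as coordinates on $U$ the ten real numbers $t$, $\sigma$ and the real and
imaginary parts of $c_1,c_2,d,\be$. By \eqref{eq:uk}, the product and the inverse
of $U$ are polynomials with integer coefficients in these coordinates. The same
polynomials define a group $U(R)$, with underlying set $R^{10}$, for each
commutative ring $R$. Thus $U(\re)=U$, and $U(\bc)$ is a complex Lie group
biholomorphic to $\bc^{10}$. We embed $U(\O)$ in $U(\re)\times U(\bc)$ by applying
$e\mapsto(e,e')$ to each coordinate (Example~\ref{ex:inoue}). It is then a
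uniform lattice. Indeed, it is discrete, and it gives uniform lattices in the
normal vector subgroup $K(\re)\times K(\bc)\cong(\re\times\bc)^8$ and in the
quotient $(\re\times\bc)^2$.

By \eqref{eq:nk}, an element $(\la,\tau)\in N$ acts on $U$ by a polynomial map
with coefficients in $\bz[\Re\la,\Im\la]$. The same polynomials give an action of
$N$ on $U(\bc)$ by holomorphic automorphisms. By \eqref{eq:dk}, an element
$(\mu,\kappa)\in A$ multiplies each coordinate of $U$ by a Laurent monomial in
$\mu,\kappa$. Let
\[
A_\bz=\{(\al^j,\al^l):\ j,l\in\bz\}\subset A .
\]
We let $(\al^j,\al^l)$ act on $U(\bc)$ by the same monomials, evaluated at
$(\al'^{\,j},\al'^{\,l})$. These maps are automorphisms, and they commute with the
action of $N$, because both properties are identities between Laurent
polynomials in $\mu,\kappa$ which hold for all positive $\mu,\kappa$. Since $\al$
is a unit, the group $N_\bz\times A_\bz$ preserves $U(\O)$. Hence
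\[
\Ga=U(\O)\rtimes(N_\bz\times A_\bz)
\]
is a uniform lattice in the Lie group
\[
G=\bigl(U(\re)\times U(\bc)\bigr)\rtimes(N\times A_\bz).
\]
The identity component of $G$ is $G^0=(U(\re)\times U(\bc))\rtimes N$.

Put $\wh\Om=\Om\times U(\bc)$. This is a complex manifold of dimension $19$. The
group $G$ acts on it by biholomorphisms:
\[
(g,g',\nu)\cdot(P,v)=\bigl(g\nu P,\ g'\,\nu(v)\bigr),
\qquad g\in U(\re),\ g'\in U(\bc),\ \nu\in N\times A_\bz .
\]
We write $\pi$ also for the map $(P,v)\mapsto\pi(P)$. By
Proposition~\ref{prop:bundle}, $\pi\colon\wh\Om\to Q$ is a principal $G^0$-bundle,
with local sections $(e_j,1)$. In particular $\wh\Om$ is connected. By
\eqref{eq:Q} the group $A_\bz$ acts freely and properly discontinuously on $Q$,
and $Q/A_\bz\cong(A/A_\bz)\times Q_0$, where $A/A_\bz$ is a torus. So
$\wh\Om\to Q/A_\bz$ is a principal $G$-bundle, and we obtain:

\begin{Proposition}\label{prop:quot}
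The group $\Ga$ acts freely and properly discontinuously on $\wh\Om$. The
quotient $X^*=\Ga\backslash\wh\Om$ is a connected complex manifold of dimension
$19$, and the induced map $X^*\to Q/A_\bz$ is proper.
\end{Proposition}

\subsection{Proof of Theorem B}

Since $(a,p)\ne(0,0)$ on $\Om$, we can define
\[
\Phi\colon\wh\Om\to T,\qquad \Phi=[\,a:p:aq-2bp\,].
\]
In the two charts of $T$ it reads
\begin{equation}\label{eq:Phi}
(w,\zeta)=\Bigl(\frac pa,\ q-\frac{2bp}a\Bigr),\qquad
(y,x)=\Bigl(\frac ap,\ \frac{aq}p-2b\Bigr).
\end{equation}
Differentiating with respect to $(p,q)$ in the first chart, and with respect to
$(a,b)$ in the second, we see that $\Phi$ is a holomorphic submersion.

The functions $a$, $p$ and $aq-2bp$ are invariant under $U(\re)\times U(\bc)$,
and $\delta(\mu,\kappa)$ multiplies all three by $\mu$. The map $n(\la,\tau)$ sends
$p$ to $p+\la a$, and sends $aq-2bp$ to
\[
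a(q+2\la b+|\la|^2+i\tau)-2(b+\bar\la)(p+\la a)
=(aq-2bp)-2\bar\la p+(i\tau-|\la|^2)a .
\]
Comparing with \eqref{eq:proj}, we conclude that $\Phi$ is equivariant with
respect to the projection $G\to N$. This projection maps $\Ga$ onto $N_\bz$.
Moreover, for $a\ne0$,
\[
\frac\Delta{|a|^2}=|w-\bar b|^2+\Re q-|b|^2=|w|^2+\Re(q-2bw)=|w|^2+\Re\zeta .
\]
Hence
\begin{equation}\label{eq:rho}
\rho\circ\Phi=\rho_Q\circ\pi\quad\text{on }\wh\Om .
\end{equation}
Statement (ii) now follows from \eqref{eq:cpt} and Proposition~\ref{prop:quot}.

To prove (i), fix $s\in T$. Let $N_s\subset N$ be its stabilizer, and put
\[
F_s=\Phi^{-1}(s),\qquad Q_s=\{\rho_Q=\rho(s)\},\qquad
G_s^0=\bigl(U(\re)\times U(\bc)\bigr)\rtimes N_s .
\]
By \eqref{eq:rho} and Example~\ref{ex:model}(a) we have
$\pi^{-1}(Q_s)=\Phi^{-1}(N\cdot s)$. So each $G^0$-orbit over $Q_s$ meets $F_s$ in
exactly one $G^0_s$-orbit. In particular $F_s\neq\emptyset$, and $\Phi$ is
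surjective. The orbit map $N\to N\cdot s$ has a continuous section, so a local
section of $\pi$ over $Q_s$ can be moved into $F_s$ by a continuous family of
elements of $N$. Therefore $F_s\to Q_s$ is a principal $G_s^0$-bundle.

By Example~\ref{ex:model}(b), $N_s$ is either trivial or equal to $Z$. In both
cases $G^0_s$ is connected. Since $Q_s$ is connected, so is $F_s$. In both cases,
too, $N_s\cap N_\bz$ is a uniform lattice in $N_s$. Thus the stabilizer of $F_s$
in $\Ga$, which is
\[
\Ga_s=U(\O)\rtimes\bigl((N_s\cap N_\bz)\times A_\bz\bigr),
\]
is a uniform lattice in $G_s^0\rtimes A_\bz$. Now $F_s\to Q_s/A_\bz$ is a principal
bundle with group $G_s^0\rtimes A_\bz$, and its base is compact by
\eqref{eq:cpt}. Hence $\Ga_s\backslash F_s$ is compact. \qed

\medskip
The fibers of $\Phi$ descend to a holomorphic foliation $\fa^*$ of codimension
two on $X^*$. By Theorem B its leaves are the compact manifolds
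$L_s=\Ga_s\backslash F_s$, and $L_s=L_{s'}$ if and only if $s$ and $s'$ lie in the
same orbit of $N_\bz$. Let $D\subset X^*$ be the image of
$\Phi^{-1}(T_\infty)=\{a=0\}$. It is a smooth invariant hypersurface, and it is
compact by Theorem B(ii). It is connected, because $\{a=0\}$ is a principal
$G^0$-bundle over a level set of $\rho_Q$.

\begin{Proposition}\label{prop:hol}
The leaves in $D$ are the fibers of a holomorphic submersion
$D\to\bc/2\bz[i]$. Each such leaf $L$ has infinite cyclic holonomy, generated by
$(x,y)\mapsto(x+iy,y)$. It is not stable, it cannot be separated from some other
leaf by invariant open sets, and each neighborhood of $L$ meets leaves of
arbitrarily large volume, for any Riemannian metric.
\end{Proposition}

\begin{proof}
By Example~\ref{ex:model}(b), the function $x=-2b$ induces the required
submersion. Let $L=L_s$ with $s=[0:1:x_0]$. As $F_s$ is connected, the covering
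$F_s\to L$ gives an epimorphism $\pi_1(L)\to\Ga_s$. The holonomy of $L$ is its
composition with the action of $\Ga_s$ on the germ $(T,s)$. The image of $\Ga_s$
in $N$ is $\{0\}\times\bz$, so the statement on holonomy follows from
Example~\ref{ex:model}(c).

A local section of $\Phi$ at $s$ gives a transversal $\Sigma$ in a foliated chart
of $X^*$, with coordinates $(x,y)$. Fix $\varepsilon\in(0,2)$ so small that
$\{|x-x_0|\le\varepsilon,\ |y|\le\varepsilon\}\subset\Sigma$. For each integer
$j\ge1$, the $j+1$ points
\[
\bigl(x_0+il\varepsilon/j,\ \varepsilon/j\bigr),\qquad l=0,1,\dots,j,
\]
lie in one orbit of $N_\bz$, hence on one leaf $L_j$. As $j\to\infty$, the first
of these points tends to $(x_0,0)\in L$. The last one tends to
$(x_0+i\varepsilon,0)$, which lies on a leaf $L'\ne L$ because
$i\varepsilon\notin2\bz[i]$. So every invariant neighborhood of $L$ meets every
neighborhood of $L'$. Since $L$ and $L'$ are disjoint compact sets, $L$ is not
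stable. Finally, $L_j$ contains $j+1$ disjoint plaques of our chart, whose
volumes are bounded below independently of $j$. Hence the volume of $L_j$ tends
to infinity.
\end{proof}

\section{Global instability}

In this section we prove Theorem A. It remains to compactify $X^*$ at the end
where $\rho\circ\Phi\to-\infty$. From now on we write $\rho$ also for the function
induced on $X^*$. It is continuous, with values in $(-\infty,+\infty]$, and
$D=\{\rho=+\infty\}$.

The function $\psi$ does not involve $q$. By \eqref{eq:Phi} we may therefore
replace the coordinate $q$ by $\zeta$ on the set $\{a\ne0\}$, and write
\[
\wh\Om\cap\{a\ne0\}=W\times\bc_\zeta,\qquad
W=\{(a,b,p;z):\ a\ne0,\ \psi\ne0\}\times U(\bc).
\]
In the formulas (1)--(4), neither $q$ nor $\tau$ occurs in the transform of any
coordinate other than $q$. Also $Z$ acts trivially on $U$ by \eqref{eq:nk}, so it
is central in $G$. Hence $G/Z$ acts holomorphically on $W$, and
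$\Ga'=\Ga/(\Ga\cap Z)$ is a uniform lattice in $G/Z$.

\begin{Lemma}\label{lem:Y}
The group $\Ga'$ acts freely and properly discontinuously on $W$, and
$Y=\Ga'\backslash W$ is a compact connected complex manifold.
\end{Lemma}

\begin{proof}
The section $e_1$ of \eqref{eq:sec} gives a $G^0$-equivariant homeomorphism
\[
\wh\Om\cap\{a\ne0\}\cong G^0\times\{(a,\psi,\Delta)\in\bc^*\times\bc^*\times\re\}.
\]
The space $W$ is the quotient of the left hand side by the translations
$q\mapsto q+c$, $c\in\bc$, and these commute with $G$. The imaginary translations
are the elements of $Z$. By \eqref{eq:sec}, a real translation by $c$ acts on the
right hand side by $\Delta\mapsto\Delta+c|a|^2$. Thus
$W\cong(G^0/Z)\times\bc^*\times\bc^*$. It follows that $W$ is connected, and that
$(a,\psi)$ makes it a principal $G/Z$-bundle over the compact manifold
$(\bc^*\times\bc^*)/A_\bz$.
\end{proof}

\begin{Proposition}\label{prop:cusp}
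There is a Hermitian holomorphic line bundle $\L\to Y$ with the following
properties.
\begin{itemize}
\item[\rm(i)] The complement of the zero section is biholomorphic to
$X^*\setminus D$, in such a way that the norm corresponds to $e^{2\pi\rho}$.
\item[\rm(ii)] There is a proper holomorphic submersion $\Pi\colon\L\to S$ onto a
complex surface, with connected fibers. Each fiber is either contained in the
zero section or disjoint from it, and those of the second kind are the leaves of
$\fa^*$ in $X^*\setminus D$.
\end{itemize}
\end{Proposition}

\begin{proof}
The group $\Ga\cap Z$ acts on $W\times\bc_\zeta$ by $\zeta\mapsto\zeta+i\tau$ with
$\tau\in\bz$. So the quotient by it is $W\times\bc^*$, with coordinate
$\xi=e^{2\pi\zeta}$ on the second factor. Let $\gamma\in\Ga'$ have image $\la$ in
$N_\bz/(N_\bz\cap Z)=\bz[i]$. By \eqref{eq:aff}, $\gamma$ transforms the functions
$w=p/a$ and $\xi$ by
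\begin{equation}\label{eq:theta}
(w,\xi)\mapsto\Bigl(w+\la,\ \xi\exp\bigl(-2\pi(2\bar\la w+|\la|^2)\bigr)\Bigr).
\end{equation}
This action extends to $W\times\bc$ and is linear in $\xi$. By Lemma~\ref{lem:Y},
$\L=\Ga'\backslash(W\times\bc)$ is a holomorphic line bundle over $Y$, and the
complement of its zero section is $X^*\setminus D$. The function
$|\xi|e^{2\pi|w|^2}$ is invariant under \eqref{eq:theta}, so it is a Hermitian
norm on $\L$. For $\xi\neq0$ it equals $e^{2\pi\rho}$. This proves (i).

Formula \eqref{eq:theta} also defines an action of $\bz[i]$ on $\bc^2$. The
quotient $S$ is a Hermitian line bundle over the elliptic curve $\bc/\bz[i]$.
The submersion $(w,\xi)\colon W\times\bc\to\bc^2$ descends to a surjective
holomorphic submersion $\Pi\colon\L\to S$. It preserves norms and $Y$ is compact,
so it is proper. The fiber over the class of $(w_0,\xi_0)$ is the image of
$\{w=w_0\}\times\{\xi_0\}$. For any $\zeta_0\in\bc$, the subset $\{w=w_0\}$ of $W$ is
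isomorphic to $F_{s}$ with $s=[1:w_0:\zeta_0]$, so it is connected. If
$\xi_0=e^{2\pi\zeta_0}$, then the fiber is the leaf $L_s$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem A]
Glue $X^*$ and $\L$ along their common open subset $X^*\setminus D$, and call the
result $X$. Identifying $Y$ with the zero section, we have
\[
X=X^*\sqcup Y=\L\sqcup D .
\]
By Proposition~\ref{prop:cusp}(i), $\rho$ extends to a continuous function
$X\to[-\infty,+\infty]$ with $Y=\{\rho=-\infty\}$ and $D=\{\rho=+\infty\}$. Two
points of $X$ either lie together in one of the Hausdorff open sets $X^*$ and
$\L$, or else one is in $Y$ and the other in $D$, and then $\rho$ separates them.
So $X$ is a connected Hausdorff complex manifold of dimension $19$. The set
$\{\rho\ge0\}$ is compact by Theorem B(ii), and $\{\rho\le0\}$ is the closed unit
disc bundle of $\L$ over the compact manifold $Y$. Hence $X$ is compact.

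By Proposition~\ref{prop:cusp}(ii), the foliation $\fa^*$ and the fibration $\Pi$
agree on $X^*\setminus D$. Together they define a nonsingular holomorphic
foliation $\fa$ of codimension two on $X$, and all its leaves are compact.
Statement (i) holds because $X\setminus D=\L$. Statements (ii) and (iii) follow
from Proposition~\ref{prop:hol}.
\end{proof}

\begin{proof}[Proof of the Corollary]
The case $\ell=1$ is Kaup's theorem \cite{Ka}. It also follows from the theorem
of \cite{EMS,Vo} that compact smooth foliations of real codimension two on closed
manifolds are stable. For $\ell\ge2$, foliate $X\times\bp^{\ell-2}$ by the
manifolds $L\times\{\mathrm{pt}\}$, with $L$ a leaf of $\fa$. This foliation is
compact, holomorphic and of codimension $\ell$, and it is not stable.
\end{proof}

\subsection{Remarks on stability}

The restrictions of $\fa$ to $D$ and to $X\setminus D$ are both fibrations. The
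first fact is an instance of Rib\'on's theorem \cite[Theorem 1]{Ri2}, with $V=D$.
Theorem A shows that the bound on the codimension of $V$ in that theorem is
sharp.

Pereira \cite{Pe} proved that if a holomorphic foliation of a compact K\"ahler
manifold has one compact leaf with finite holonomy, then all its leaves are
compact with finite holonomy. By Theorem A, the K\"ahler hypothesis cannot be
dropped in codimension two, even if all leaves are assumed to be compact from
the outset.

Our leaves have dimension $17$. Multiplying them by projective spaces gives
examples with leaves of any larger dimension. We do not know the least dimension
of an unstable example of codimension two, nor whether there is one with K\"ahler
leaves.

\section{The associated foliation with Bott-Morse singularities}

\begin{proof}[Proof of Theorem C]
Choose a diffeomorphism $\chi\colon\re\to(0,1)$ such that $\chi(c)=e^{4\pi c}$ for
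$c\le-1$ and $\chi(c)=1-1/c$ for $c\ge2$. Put $\chi(-\infty)=0$, $\chi(+\infty)=1$
and $f=\chi\circ\rho$. This function is constant on the leaves of $\fa$. On
$X\setminus(Y\cup D)$ we have $\rho=\Re\zeta+|w|^2$, so $f$ is smooth and has no
critical points there. Near $Y$ and near $D$ we have, respectively,
\[
f=\bigl|\,\xi\,e^{2\pi|w|^2}\bigr|^2,\qquad
f=1-\bigl|\,a/\sqrt\Delta\,\bigr|^2 .
\]
Here $\xi$ and $a$ are local holomorphic coordinates which define $Y$ and $D$, and
$\Delta>0$ near $D$. So $f$ is smooth, and $Y$ and $D$ are nondegenerate critical
manifolds, of minima and of maxima. The gradient flow of $f$ shows that
$\{f\le1/2\}$ and $\{f\ge1/2\}$ are $2$-disc bundles over $Y$ and $D$. The sets
$\{f>1-\varepsilon\}$ are invariant under $\fa$ and form a basis of neighborhoods
of $D$. Thus $D$ is stable, while its leaves are not, by Theorem A.
\end{proof}

In the language of \cite{SS}, the levels of $f$ form a compact foliation of real
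codimension one with Bott-Morse singularities, whose singular set has two
components of center type. This foliation is stable, and each of its leaves is a
union of leaves of $\fa$. The leaves of $\fa$ which approach a point of $D$
therefore stay close to $D$, and the instability of $\fa$ consists entirely in
their spreading along $D$.

\end{document}
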